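\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fv}{\mathfrak v}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tM}{\widetilde M}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\bn}{\mathbf n}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}

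\title[Exponential mixing of time changes]
{On the exponential mixing of time changes of partially hyperbolic homogeneous flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that every smooth time change of a partially hyperbolic homogeneous flow on a compact quotient of a simple Lie group is exponentially mixing. The same holds for semisimple groups if the flow is partially hyperbolic in each simple factor. The center may have any dimension and may grow polynomially, and the time change need not be small or generic. For these flows this answers a question of W.~Wu, and it implies that the topological entropy is $C^1$ continuous at the time-one maps. Examples include geodesic flows of closed locally symmetric spaces of negative curvature, frame flows of hyperbolic manifolds and Weyl chamber flows. We also prove that a smooth suspension of a hyperbolic toral automorphism, in any dimension, is exponentially mixing as soon as it is topologically mixing. Our technique extracts cancellation from the failure of the strong foliations to be smooth.
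\end{abstract}

\maketitle

\section{Introduction}
The rate of mixing measures how fast a dynamical system forgets its initial state, and an exponential rate has many consequences. One of them concerns entropy. Wu \cite{Wu} proved that the topological entropy is lower semicontinuous at a dynamically coherent partially hyperbolic diffeomorphism whose center grows subexponentially and whose unstable disks equidistribute exponentially fast. The last condition is called property (EM), and the examples of it in \cite{Wu} are homogeneous. That paper asks whether property (EM) survives if one keeps the orbits of a homogeneous flow and changes the speed along them \cite[Remark 1.3 and Section 5.2.4]{Wu}. This is the problem we address here.

For Anosov flows the problem is part of the conjecture, attributed to Bowen and Ruelle \cite{BR}, that topological mixing implies exponential mixing. Most known results need some structure on the strong foliations:
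\begin{enumerate}
\item For homogeneous flows, exponential mixing follows from the theory of unitary representations; see Moore \cite{Mo}, Ratner \cite{Ra} and Kleinbock and Margulis \cite{KM}.
\item After the stretched exponential bounds of Chernov \cite{Ch}, Dolgopyat \cite{Do} proved exponential mixing for Anosov flows whose strong foliations are $C^1$ and not jointly integrable. Butterley and War \cite{BW} need regularity of the stable foliation only.
\item Liverani \cite{Li} proved exponential mixing for Anosov flows preserving a contact form.
\end{enumerate}
A typical time change destroys each of these structures. Already for the geodesic flow of a hyperbolic surface, the new strong foliations are in general not $C^1$ (cf. \cite{FH}). Without such structure, the following is known:
\begin{enumerate}
\item Anosov flows with jointly non-integrable strong foliations mix faster than any power of the time \cite{Do}.
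\item Tsujii \cite{Ts} proved exponential mixing for generic volume preserving Anosov flows in dimension three. Tsujii and Zhang \cite{TZ} proved it for all topologically mixing $C^\infty$ Anosov flows in dimension three.
\end{enumerate}
We know of no earlier proof, for any of the flows considered below in dimension greater than three, that all its mixing smooth time changes are exponentially mixing. Besides the low regularity, one has to deal with several rates of expansion and with a center direction which may be non-abelian, non-compact and of polynomial growth.

Our proof rests on a dichotomy. If the strong foliations of the time change are smooth, they come from an action of the Lie group on $G/\Gamma\times\RR$, and an uncertainty principle for unitary representations applies. If they are not smooth, then they stay away from polynomials at every scale. We turn this into a power saving by applying the Cauchy--Schwarz inequality many times to a family of non-commuting unitary operators. Repeated differences remove everything which is smooth along unstable leaves, including the whole action of the center, and only the non-smooth part survives. In both cases we find that averaging along unstable and then stable leaves is a smoothing operator, and we show that this alone implies exponential mixing.

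The idea of studying the strong bundles modulo polynomials is due to Tsujii \cite{Ts} and to Tsujii and Zhang \cite{TZ}, and the dichotomy is a relative of the one for Weierstrass functions \cite{KMY}. The repeated use of the Cauchy--Schwarz inequality is modeled on the uniformity norms of Gowers \cite{Go}. We also use the Hopf argument in the form given by Coud\`ene \cite{Co}, and the thickening argument of Margulis (cf. \cite{KM}).

\subsection{Statement of main results}
Let $G$ be a connected Lie group with Lie algebra $\fg$, let $\Gamma$ be a cocompact lattice, and let $m$ be the $G$-invariant probability measure on $M=G/\Gamma$. An element $X\in\fg$ defines the flow $x\mapsto a_tx$, where $a_t=\exp(tX)$. Given a positive function $\tau\in C^\infty(M)$, the \emph{time change} $\varphi$ is the flow generated by $X/\tau$. Thus
$$\varphi_{\tau_t(x)}(x)=a_tx,\qquad\text{where }\ \tau_t(x)=\int_0^t\tau(a_\xi x)\,d\xi .$$
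It preserves the probability measure $\mu$ proportional to $\tau m$.

\begin{definition}
The flow $\varphi$ is \emph{exponentially mixing} if for every $\beta\in(0,1]$ there are $C,\gamma>0$ such that for all $\beta$-H\"older functions $\phi,\psi$ and all $t\ge0$,
$$\left|\int(\phi\circ\varphi_t)\,\psi\,d\mu-\int\phi\,d\mu\int\psi\,d\mu\right|\le Ce^{-\gamma t}\|\phi\|_{C^\beta}\|\psi\|_{C^\beta}.$$
\end{definition}

Here is the main theorem.

\begin{TheoremA}
Let $G$ be a connected semisimple Lie group and $\Gamma$ a cocompact lattice. Suppose that on each simple ideal of $\fg$, the map $\ad X$ has an eigenvalue with nonzero real part. Then every $C^\infty$ time change of $(G/\Gamma,a_t)$ is exponentially mixing.
\end{TheoremA}

If $G$ is simple, the hypothesis says exactly that $a_t$ is non-quasiunipotent, that is, partially hyperbolic. We do not assume that $\ad X$ is diagonalizable.

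Let $f$ be a partially hyperbolic diffeomorphism preserving a smooth probability measure $\mu$. Denote by $W^u_f(x,\rho)$ the ball of radius $\rho$ in the unstable leaf of $x$ and by $m^u_x$ the Riemannian volume of this leaf. Following \cite{Wu}, $f$ has \emph{property (EM)} if there are $l\ge1$ and $C,\gamma,\rho_0>0$ such that for every $W=W^u_f(x,\rho)$ with $\rho\le\rho_0$ and every $n\ge1$,
$$\left|\int_W(\phi\circ f^n)\,\psi\,dm^u_x-\int\phi\,d\mu\int_W\psi\,dm^u_x\right|\le Ce^{-\gamma n}\|\phi\|_{C^l}\|\psi\|_{C^l}.$$
We write $\htop$ for the topological entropy and $\htop^u$ for the unstable topological entropy of \cite{HHW}.

\begin{TheoremB}
Let $\varphi$ be as in Theorem A and $f=\varphi_{t_0}$ with $t_0>0$. Then $f$ has property (EM), and both $\htop$ and $\htop^u$ are continuous at $f$ in the $C^1$ topology.
\end{TheoremB}

The same method applies to the other classical family of Anosov flows.

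\begin{TheoremC}
Let $(M,a_t)$ be the suspension flow of a hyperbolic automorphism of $\mathbb T^n$, with generator $X$, and let $\varphi$ be its time change by a positive $\tau\in C^\infty(M)$. Then either $\varphi$ is exponentially mixing, or $\tau-Xw$ is constant for some $w\in C^\infty(M)$. In the second case $\varphi$ is not topologically mixing.
\end{TheoremC}

\begin{remark}
Theorems A and C confirm the Bowen--Ruelle conjecture, for the invariant volume, for all smooth time changes of locally symmetric geodesic flows in negative curvature and of suspensions of hyperbolic toral automorphisms. They do not cover flows on products which are quasiunipotent in some factor; see Section \ref{s:concl}.
\end{remark}

In Section 2 we describe the strong foliations of a time change and give a criterion for exponential mixing. Section 3 treats the case of smooth strong foliations. Section 4 treats the remaining case and completes the proof of Theorem A. The last section contains the proofs of Theorems B and C, together with examples.

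\section{Time changes and their strong foliations}
Until Section \ref{s:toral}, $G$ and $X$ are as in Theorem A. We may assume that $G$ is simply connected, hence a product of simple factors, and that $\int\tau\,dm=1$. The letters $C$ and $\delta$ denote positive constants which may change from line to line. They depend only on $G,\Gamma,X,\tau$ and on auxiliary choices made once and for all.

\subsection{Definitions and basic properties}
Fix a right invariant metric on $G$ and let $|g|$ be the distance from $g$ to the identity. We regard $Y\in\fg$ as the vector field $Y\phi(x)=\frac{d}{dt}\phi(e^{tY}x)|_{t=0}$, so that $d\tau(x)\in\fg^*$.

Let $\fg_\lambda$ be the sum of the generalized eigenspaces of $\ad X$ whose eigenvalues have real part $\lambda$. Put
$$\fu=\bigoplus_{\lambda>0}\fg_\lambda,\qquad\fc=\fg_0,\qquad\fs=\bigoplus_{\lambda<0}\fg_\lambda,$$
and let $H^+,L,H^-$ be the corresponding connected subgroups. The groups $H^\pm$ are nilpotent and simply connected. There are $0<\lambda_0<\Lambda$ such that for $t\ge0$,
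$$\|\Ad(a_t)|_\fs\|+\|\Ad(a_{-t})|_\fu\|\le Ce^{-\lambda_0t},\qquad\|\Ad(a_{\pm t})\|\le Ce^{\Lambda t},$$
while $\Ad(a_{\pm t})|_\fc$ grows at most polynomially. The space $\fu+\fs+\sum_{\lambda>0}[\fg_\lambda,\fg_{-\lambda}]$ is an ideal, and by hypothesis it meets every simple ideal nontrivially. Hence
\begin{equation}\label{e:span}
\fg=\fu+\fs+[\fu,\fs].
\end{equation}

It is convenient to work on $\tM=M\times\RR$, with the measure $dm\,dr$ and the map $p(x,r)=\varphi_r(x)$. For $h\in H^\mp$ define
$$\Delta(x,h)=\lim_{t\to\pm\infty}\big(\tau_t(hx)-\tau_t(x)\big),$$
and set
$$\tilde a_t(x,r)=(a_tx,\ r-\tau_t(x)),\qquad\tilde h(x,r)=(hx,\ r+\Delta(x,h)).$$
These formulas define measure preserving actions of $\RR$, $H^+$ and $H^-$ which commute with translations in $r$. With $h_t=a_tha_{-t}$, one checks directly that
\begin{equation}\label{e:rel}
p\circ\tilde a_t=p,\qquad\tilde a_t\circ\tilde h=\tilde h_t\circ\tilde a_t.
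\end{equation}
Define $\alpha^-:M\to\fs^*$ and $\alpha^+:M\to\fu^*$ by
$$\alpha^-(x)=\int_0^\infty d\tau(a_tx)\Ad(a_t)|_\fs\,dt,\qquad\alpha^+(x)=-\int_{-\infty}^0d\tau(a_tx)\Ad(a_t)|_\fu\,dt.$$
For $e^Y\in H^\pm$ we have
\begin{equation}\label{e:delta}
\Delta(x,e^Y)=\int_0^1\alpha^\pm(e^{\xi Y}x)Y\,d\xi.
\end{equation}
So the three actions are generated by $\tilde X=X-\tau\partial_r$ and $\tilde Y=Y+(\alpha^\pm Y)\partial_r$.

\begin{lemma}\label{l:reg}
There is $\theta\in(0,1)$ such that the following hold for $|h|\le1$.
\begin{enumerate}
\item The maps $\alpha^\pm$ are $\theta$-H\"older, and $\|\Delta(\cdot,h)\|_{C^\theta}\le C|h|$ for $h\in H^\pm$.
\item All derivatives of $\alpha^-$ along $\fc+\fs$ and of $\alpha^+$ along $\fc+\fu$ exist and are continuous. In particular $\Delta(x,e^s)=\alpha^-(x)s+O(|s|^2)$ for $s\in\fs$. Moreover $(z,h)\mapsto\Delta(zx,h)$ is smooth on $L\times H^+$, with derivatives bounded near the identity uniformly in $x$.
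\item If $h\in H^\mp$ and $r$ stays in a bounded set, then the distance between $\varphi_{\pm t}(p\tilde h(x,r))$ and $\varphi_{\pm t}(p(x,r))$ is at most $Ce^{-\delta t}$ for $t\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The integrand defining $\alpha^-$ has $C^\theta$ norm $O(e^{(\theta\Lambda-\lambda_0)t})$. Each of its derivatives along $\fc+\fs$ is bounded by a polynomial in $t$ times $e^{-\lambda_0t}$. The case of $\alpha^+$ is symmetric. With \eqref{e:delta}, this gives (1) for $\theta<\lambda_0/\Lambda$, and (2).

For (3), choose $t'$ with $\tau_{t'}(x)=\pm t$. By \eqref{e:rel} the two points are $p\tilde h_{t'}(a_{t'}x,r)$ and $p(a_{t'}x,r)$. We have $|h_{t'}|\le Ce^{-\lambda_0|t'|}$ and $|t'|\ge t/\max\tau$.
\end{proof}

Thus $p$ maps the orbits of the lifted actions of $H^\pm$ to the strong leaves of $\varphi$. The strong bundles are $C^\infty$ exactly when $\alpha^\pm$ are.

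\subsection{A criterion for exponential mixing}
Fix bases $(U_i)$ of $\fu$ and $(S_i)$ of $\fs$. Write $\|\cdot\|$ for $L^2$ norms and $H^l$ for $L^2$ Sobolev spaces. For functions on $\tM$ put
$$\|F\|_+^2=\|F\|^2+\|\tilde XF\|^2+\sum_i\|\tilde U_iF\|^2,$$
and define $\|F\|_-$ in the same way with $\tilde S_i$ in place of $\tilde U_i$.

\begin{proposition}\label{p:crit}
Suppose that there are operators $P_R$ on $L^2(\tM)$, $R=2,4,8,\dots$, which converge strongly to the identity and satisfy:
\begin{enumerate}
\item for each $l$, the norm of $P_R:H^{-l}\to H^l$ grows at most polynomially in $R$;
\item $|\langle(P_{2R}-P_R)F_+,F_-\rangle|\le CR^{-\delta}\|F_+\|_+\|F_-\|_-$ for all $F_\pm$.
\end{enumerate}
Then $\varphi$ is exponentially mixing.
\end{proposition}

\begin{proof}
Choose $\chi,\chi_1\in C_c^\infty(\RR)$ with $\int\chi=1$ and $\chi_1=1$ on the support of $\chi$. Put $w_+(x,r)=\chi(r)\tau(x)$ and $w_-(x,r)=\chi_1(r)$. Since $\varphi$ preserves $\mu$,
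\begin{equation}\label{e:lift}
\langle w_+\,\Phi\circ p,\ w_-\,\Psi\circ p\rangle=\int\Phi\overline\Psi\,d\mu.
\end{equation}
Let $\nu^\pm$ be smooth probability measures on $H^\pm$ supported in $\{|h|\le1\}$. Define
$$\mathcal R^\pm\Phi=w_\pm\int\Phi\circ p\circ\tilde h\ d\nu^\pm(h),\qquad B(\Phi,\Psi)=\langle\mathcal R^+\Phi,\mathcal R^-\Psi\rangle.$$

\textbf{Step 1.} We show that for some $\epsilon>0$,
\begin{equation}\label{e:smoothing}
|B(\Phi,\Psi)|\le C\|\Phi\|_{H^{-\epsilon}}\|\Psi\|_{H^{-\epsilon}}.
\end{equation}
When $\tilde U_i$ or $\tilde X$ is applied to $\mathcal R^+\Phi$, the derivative falls on $w_+$ or on $\nu^+$; for $\tilde X$ this follows from \eqref{e:rel}. The same is true of $\mathcal R^-$. Hence $\|\mathcal R^\pm\Phi\|_\pm\le C\|\Phi\|$.

By Lemma \ref{l:reg}(1), the adjoints of $\mathcal R^\pm$ are bounded from $C^1(\tM)$ to $C^\theta(M)$, and $C^\theta(M)\subset H^{\theta/2}(M)$. So $\mathcal R^\pm:H^{-\theta/2}(M)\to H^{-l}(\tM)$ is bounded for large $l$.

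Therefore $(\mathcal R^-)^*(P_{2R}-P_R)\mathcal R^+$ has norm at most $CR^{-\delta}$ on $L^2$, and at most $CR^C$ from $H^{-\theta/2}$ to $H^{\theta/2}$. By interpolation its norm from $H^{-\epsilon}$ to $H^\epsilon$ is at most $CR^{-\delta/2}$ for all small $\epsilon$. Summing over $R$ and adding the term with $P_2$ gives \eqref{e:smoothing}.

\textbf{Step 2.} We show that $\varphi$ is mixing. Let $\mathcal I^\pm\subset L^2(\mu)$ consist of those $\Phi$ for which $\Phi\circ p$ is invariant under $\tilde h$ for all $h\in H^\pm$. These spaces are closed and $\varphi$-invariant. Put $\mathcal I=\mathcal I^+\cap\mathcal I^-$.

For $\Phi\in\mathcal I$, \eqref{e:lift} and \eqref{e:smoothing} give $\|\Phi\|\le C\|\Phi\|_{H^{-\epsilon}}$. Hence $\mathcal I$ is finite dimensional. It contains the indicator functions of the sublevel sets of its real elements, so it is spanned by the indicator functions of a finite partition. The flow permutes the atoms, and by continuity it fixes each of them. Thus every $\Phi\in\mathcal I$ is flow invariant, and $\Phi\circ p(x,r)=\Phi(x)$. So $\Phi$ is invariant under $a_t$ and $H^\pm$, which generate $G$, and $\Phi$ is constant.

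By Lemma \ref{l:reg}(3) and the density of Lipschitz functions, every weak limit of $\phi\circ\varphi_t$ as $t\to\pm\infty$ lies in $\mathcal I^\mp$. In particular, if $\psi\perp\mathcal I^+$ then $\psi\circ\varphi_{-t}\to0$ weakly as $t\to+\infty$. By duality, every weak limit of $\phi\circ\varphi_t$ as $t\to+\infty$ lies in $\mathcal I^+$ as well as in $\mathcal I^-$. So it is constant, which proves mixing.

\textbf{Step 3.} Let $\mathcal C(t)$ be the supremum of $|\int(\phi\circ\varphi_t)\overline\psi\,d\mu|$ over $\phi,\psi$ of zero mean in the unit ball of $H^\epsilon$. This ball is compact in $L^2$, so $\mathcal C(t)\to0$ by Step 2.

For such $\phi,\psi$ put $\Phi=\psi\circ\varphi_{-t}$ and $\Psi=\phi\circ\varphi_t$. Their $H^{-\epsilon}$ norms are at most $C\,\mathcal C(t)$. By Lemma \ref{l:reg}(3) and interpolation between $L^2$ and $H^l\subset C^1$, there is $\gamma>0$ with
$$\|\mathcal R^+\Phi-w_+\,\Phi\circ p\|+\|\mathcal R^-\Psi-w_-\,\Psi\circ p\|\le Ce^{-\gamma t}.$$
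Now \eqref{e:lift} and \eqref{e:smoothing} give, for a constant $C_1\ge1$,
$$\mathcal C(2t)\le C_1\,\mathcal C(t)^2+C_1e^{-\gamma t}.$$
The function $b(t)=2C_1\max\{\mathcal C(t),e^{-\gamma t/2}\}$ then satisfies $b(2t)\le b(t)^2$. Choose $t_1$ with $b\le1/2$ on $[t_1,2t_1]$. Then $b(t)\le2^{-t/(2t_1)}$ for all $t\ge t_1$. Since $\epsilon$ may be taken arbitrarily small and $C^\beta\subset H^\epsilon$ for $\epsilon<\beta$, the flow is exponentially mixing.
\end{proof}

\section{Time changes with smooth strong foliations}

\subsection{An uncertainty principle}
Let $\pi$ be a unitary representation of $G$. In this subsection we write $Z$ for $d\pi(Z)$. By an \emph{$R$-average}, $R\ge2$, we mean an operator
$$J=\int_\fg\pi(e^{Y/R})\,\zeta_R(Y)\,dY,$$
where the functions $\zeta_R$ are supported in a fixed small ball and each of their derivatives is bounded uniformly in $R$. Fix an even function $\zeta\ge0$ of this kind with $\int\zeta=1$, and let $J_R$ be the $R$-average with $\zeta_R=\zeta$.

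Differentiating $\pi(e^{Y/R})$ in $Y$ and integrating by parts, we see that for fixed $Z\in\fg$,
\begin{equation}\label{e:av}
R^{-1}ZJ,\quad R^{-1}JZ\quad\text{and}\quad ZJ-JZ\quad\text{are $R$-averages}.
\end{equation}
The operator $J_{2R}-J_R$ is an $R$-average whose density has integral zero, and so is the divergence of a compactly supported vector field. Integrating by parts again, for any basis $(Z_i)$ of $\fg$ we obtain
\begin{equation}\label{e:div}
J_{2R}-J_R=R^{-1}\sum_iZ_iJ^{(i)},\qquad\text{with $R$-averages }J^{(i)}.
\end{equation}

\begin{lemma}\label{l:unc}
For every unitary representation and all vectors $f_\pm$,
$$|\langle(J_{2R}-J_R)f_+,f_-\rangle|\le CR^{-1/5}\Big(\|f_+\|+\sum_i\|U_if_+\|\Big)\Big(\|f_-\|+\sum_i\|S_if_-\|\Big).$$
\end{lemma}

\begin{proof}
Assume that both brackets on the right equal $1$. By \eqref{e:span} and \eqref{e:div} it suffices to bound $R^{-1}\langle ZJf_+,f_-\rangle$, where $J$ is an $R$-average and $Z$ lies in $\fu$, lies in $\fs$, or equals $[U,S]$ with $U\in\fu$, $S\in\fs$. In the first case $\|ZJf_+\|\le C$ by \eqref{e:av}. In the second case we move $Z$ onto $f_-$. Both give the bound $C/R$.

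In the third case put $f_0=Jf_+$ and $f_1=R^{-1}Zf_0$. By \eqref{e:av}, the vectors $f_0,f_1,Uf_0,Uf_1$ are bounded, and $\|Yf_0\|\le CR|Y|$ for $Y\in\fg$. For $|s|\le1$ we have $\Ad(e^{-sS})U=U+sZ+O(s^2)$. Hence
$$-\langle\pi(e^{sS})f_0,Uf_1\rangle=\langle\pi(e^{sS})Uf_0,f_1\rangle+sR\langle\pi(e^{sS})f_1,f_1\rangle+O(s^2R),$$
which gives
$$|\langle\pi(e^{sS})f_1,f_1\rangle|\le C\min\Big\{1,\ \frac1{R|s|}+|s|\Big\}.$$
Let $A$ be the average of $\pi(e^{sS})$ over $0\le s\le R^{-1/2}$. Expanding the square, we get $\|Af_1\|^2\le CR^{-1/2}\log R$. Also $\|A^*f_--f_-\|\le CR^{-1/2}$. Therefore $|\langle f_1,f_-\rangle|\le CR^{-1/5}$.
\end{proof}

Suppose now that $G$ acts smoothly on $\tM$, covering its action on $M$, preserving the measure and commuting with translations in $r$. Let $J_R$ be defined by the resulting representation on $L^2(\tM)$. Denote by $b$ the Fourier variable dual to $r$, put $\eta=\min\{1/20,\theta\}$, and let $Q_R$ be the projection onto the frequencies $|b|\le R^\eta$. It commutes with $J_R$, $\tilde X$, $\tilde U_i$ and $\tilde S_i$. We take
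$$P_R=J_RQ_R.$$
These operators converge strongly to the identity. The generators of the action and $\partial_r$ form a frame on $\tM$, so \eqref{e:av} gives condition (1) of Proposition \ref{p:crit}. To verify condition (2) we will estimate the two terms of
\begin{equation}\label{e:two}
P_{2R}-P_R=(J_{2R}-J_R)Q_R+J_{2R}(Q_{2R}-Q_R).
\end{equation}

\subsection{Lifting the action of $G$}

\begin{lemma}\label{l:eig}
If $w\in C^\infty(M)$ and the functions $w\circ a_t$ span a finite dimensional space, then $w$ is invariant under $H^+$ and $H^-$.
\end{lemma}

\begin{proof}
The flow acts unitarily on this space, so we may assume that $w$ is an eigenfunction. Then $|w(hx)-w(x)|=|w(a_thx)-w(a_tx)|$, which tends to $0$ as $t\to\mp\infty$ for $h\in H^\pm$.
\end{proof}

\begin{proposition}\label{p:smooth}
If $\alpha^+$ and $\alpha^-$ are $C^\infty$, then $\varphi$ is exponentially mixing. In particular, $a_t$ itself is exponentially mixing.
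\end{proposition}

\begin{proof}
Let $\hat\fg$ be the Lie algebra of vector fields generated by the $\tilde U_i$ and the $\tilde S_i$. Its elements have the form $Y+w\partial_r$, with $Y\in\fg$, $w\in C^\infty(M)$ and $\int w\,dm=0$. Indeed this holds for the generators and is preserved by brackets. By \eqref{e:span} the projection $\hat\fg\to\fg$ is onto.

By \eqref{e:rel}, the flow $\tilde a_t$ preserves the finite dimensional space spanned by the brackets of any bounded length. So if $w\partial_r\in\hat\fg$, then Lemma \ref{l:eig} and \eqref{e:span} show that $w$ is constant, hence zero. Thus the projection is an isomorphism.

Let $X+w\partial_r\in\hat\fg$ be the lift of $X$. For $Y$ in $\fu$ or $\fs$, the fields $[X+w\partial_r,\tilde Y]$ and $[\tilde X,\tilde Y]$ lie in $\hat\fg$ and have the same projection, so they are equal. This says that $Y(w+\tau)=0$. Hence $w+\tau=\int\tau\,dm=1$, and the lift of $X$ is $\tilde X+\partial_r$.

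The fields in $\hat\fg$ are complete and divergence free, and they commute with $\partial_r$. Since $G$ is simply connected, they integrate to an action of $G$ on $\tM$ \cite{Pa}. We define $P_R$ with this action. Let $\|F_\pm\|_\pm\le1$. By Lemma \ref{l:unc}, the first term of \eqref{e:two} contributes $O(R^{-1/5})$ to $\langle(P_{2R}-P_R)F_+,F_-\rangle$.

For the second term let $F=(Q_{2R}-Q_R)F_+$, and let $R_0$ be a power of $2$ comparable to $R^{\eta/2}$. Summing Lemma \ref{l:unc} over the powers of $2$ between $R_0$ and $R$ gives $|\langle(J_{2R}-J_{R_0})F,F_-\rangle|\le CR_0^{-1/5}$. Finally $F$ has only frequencies $|b|>R^\eta$, and $\partial_r=(\tilde X+\partial_r)-\tilde X$. So by \eqref{e:av},
$$\|J_{R_0}F\|\le R^{-\eta}\|J_{R_0}\partial_rF\|\le CR^{-\eta}(R_0+1)\le CR^{-\eta/2}.$$
Hence Proposition \ref{p:crit} applies. For $\tau\equiv1$ we have $\alpha^\pm=0$, which gives the last assertion.
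\end{proof}

\section{Time changes with non-smooth strong foliations}
In this section we assume that $\alpha:=\alpha^-$ is not $C^\infty$.

\subsection{Non-concentration}
Let $\fg^1$ be a simple ideal, $G^1$ the corresponding factor of $G$, and $\lambda>0$ the largest number for which $\fv=\fg^1\cap\fg_\lambda$ is nonzero. We call $\fv$ the \emph{top space} of $\fg^1$. The Killing form pairs $\fg^1\cap\fg_{\lambda'}$ with $\fg^1\cap\fg_{-\lambda'}$, so all the $\lambda'$ occurring in $\fg^1$ lie in $[-\lambda,\lambda]$. Consequently
\begin{equation}\label{e:top}
[\fv,\fu]=0,\qquad[\fv,\fs]\subset\fc+\fu.
\end{equation}

We use the following special case of a theorem of Katok and Spatzier \cite{KS}. If $Y_1,\dots,Y_k$ generate the Lie algebra $\fg$, and $w\in L^2(M)$ satisfies $Y_i^jw\in L^2(M)$ for all $i$ and $j$, then $w$ is $C^\infty$.

\begin{lemma}\label{l:top}
There is a top space $\fv$ along which $\alpha$ does not have bounded derivatives of all orders.
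\end{lemma}

\begin{proof}
Since $[\fv,\fu]=0$, the Poincar\'e--Birkhoff--Witt theorem shows that the ideal generated by a top space $\fv$ is spanned by $\fv$ and its iterated brackets with $\fc+\fs$. This ideal is $\fg^1$. Hence $\fc+\fs$ and the top spaces generate $\fg$. If the lemma were false, Lemma \ref{l:reg}(2) and \cite{KS} would make $\alpha$ smooth.
\end{proof}

We fix such a $\fv$ for the rest of the section.

\begin{lemma}\label{l:min}
A nonempty closed set $E\subset M$ which is invariant under $a_t$ and $H^+$ is equal to $M$.
\end{lemma}

\begin{proof}
Otherwise choose a smooth $\phi\ge0$ which vanishes near $E$ and has $\int\phi\,dm=1$. Let $x\in E$ and let $\psi$ be a probability density supported in the $\eps$-ball about $x$, with $\|\psi\|_{C^1}\le C\eps^{-\dim G-1}$. A point of this ball has the form $qhx$, with $h\in H^+$, $q\in H^-L$ and $|q|\le C\eps$. For $t\ge1$ its image under $a_t$ is within $C\eps t^K$ of $a_thx\in E$, for a fixed $K$. With $\eps=t^{-K-1}$ we get $\int(\phi\circ a_t)\psi\,dm=0$ for large $t$. This contradicts the exponential mixing of $a_t$ given by Proposition \ref{p:smooth}.
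\end{proof}

Given vectors $u_i^0,u_i^1\in\fv$, $1\le i\le d$, and $\omega\in\{0,1\}^d$, put $u_\omega=\sum_iu_i^{\omega_i}$ and $|\omega|=\sum_i\omega_i$. Define
$$\Box\alpha(x)=\sum_{\omega\in\{0,1\}^d}(-1)^{|\omega|}\alpha(e^{u_\omega}x)\in\fs^*.$$

\begin{proposition}[Non-concentration]\label{p:nc}
Fix an integer $d>\Lambda/\lambda_0$. For every $\eps\in(0,1)$ there are independent random variables $h_*\in H^+$ and $u_i^0,u_i^1\in\fv$, $1\le i\le d$, with the following properties. The $u_i^0,u_i^1$ are identically distributed, all the variables have size at most $C\eps^{\lambda_0/(2\Lambda)}$, and for every $x\in M$,
$$\mathbb P\big(|\Box\alpha(h_*x)|\le\eps\big)\le C\eps^\delta.$$
The constants $C$ and $\delta$ may depend on $d$.
\end{proposition}

\begin{proof}
In this proof ``polynomial'' means an $\fs^*$-valued polynomial of degree less than $d$.

\textbf{Step 1: rescaling.} For $y\in M$ and $Y\in\fu$ put
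$$A_t(y,Y)=d\tau(a_te^Yy)\Ad(a_t)|_\fs,\qquad\text{so that}\quad\alpha(e^Yy)=\int_0^\infty A_t(y,Y)\,dt.$$
For $t\le0$ and bounded $Y$, the derivatives of order $j$ in $Y$ of $A_t$ are $O(e^{(\Lambda-j\lambda_0)|t|})$. Let $A_t^\circ$ be $A_t$ minus its Taylor polynomial at $Y=0$. Then $A_t^\circ$ and each of its $Y$-derivatives are $O(e^{(\Lambda-d\lambda_0)|t|})$, which is integrable. Hence
$$\mathcal W_T(y,Y)=\alpha(e^Yy)+\int_{-T}^0A_t^\circ(y,Y)\,dt$$
is continuous in $(T,y,Y)\in[0,\infty]\times M\times\fu$. For finite $T$,
\begin{equation}\label{e:rescale}
\alpha(a_{-T}e^Yy)\Ad(a_{-T})=\int_{-T}^\infty A_t(y,Y)\,dt=\mathcal W_T(y,Y)+P_{T,y}(Y),
\end{equation}
where $P_{T,y}$ is a polynomial.

For $v=(v_1,\dots,v_d)\in\fv^d$ write $\omega\cdot v=\sum_i\omega_iv_i$ and define
$$D(y,v)=\int_{-\infty}^\infty\sum_\omega(-1)^{|\omega|}A_t(y,\omega\cdot v)\,dt.$$
Differences of order $d$ annihilate polynomials, and $\fv$ is central in $\fu$. So the integral converges and
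\begin{equation}\label{e:D}
\sum_\omega(-1)^{|\omega|}\mathcal W_\infty(y,Y+\omega\cdot v)=D(e^Yy,v).
\end{equation}
In particular $D$ is continuous. Moreover $D(a_ty,\Ad(a_t)v)=D(y,v)\Ad(a_{-t})$.

Suppose that $D\equiv0$. By \eqref{e:D} all differences of order $d$ of the continuous function $\mathcal W_\infty(y,\cdot)|_\fv$ vanish, so it is a polynomial. Its coefficients are bounded uniformly in $y$. As $\int_{-\infty}^0A^\circ_t\,dt$ is smooth in $Y$, the map $\alpha$ would have bounded derivatives of all orders along $\fv$, contrary to the choice of $\fv$. Thus $D\not\equiv0$. The set of $y$ such that $D(hy,v)=0$ for all $h\in H^+$ and all $v$ is therefore a proper closed subset invariant under $a_t$ and $H^+$. By Lemma \ref{l:min} it is empty.

\textbf{Step 2: one scale.} Let $\mathbf N$ be the direct product $H^+\times\fv^{2d}$, identified with $\fu\times\fv^{2d}$ by the exponential map. We write its elements as $\bn=(Y,(u_i^0,u_i^1)_i)$. The maps $q_\omega(\bn)=e^{Y+u_\omega}$ are homomorphisms from $\mathbf N$ to $H^+$. For $\by=(y_\omega)\in M^{2^d}$ put
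$$\mathcal F_{T,\by}(\bn)=\sum_\omega(-1)^{|\omega|}\mathcal W_T(y_\omega,Y+u_\omega).$$
Set all $u_i^0=0$ and take the mixed difference of $\mathcal F_{\infty,\by}$ in the $d$ variables $u_i^1$, from $0$ to $v_i$. Only the term $\omega=(1,\dots,1)$ depends on all of these variables. By \eqref{e:D} the result is $\pm D(e^Yy_{(1,\dots,1)},v)$, and by Step 1 this is nonzero for some $Y$ and $v$. For a polynomial the result would be zero.

By compactness there are $T_*$ and a set $\mathbf B\subset\mathbf N$, the product of a closed ball in $\fu$ and $2d$ copies of a closed ball in $\fv$, such that no $\mathcal F_{T,\by}$ with $T\in[T_*,\infty]$ is a polynomial on $\mathbf B$. These functions form a compact subset of $C^0(\mathbf B,\fs^*)$. Hence, for each such function $\mathcal F$ and each polynomial $P$, the supremum norms on $\mathbf B$ satisfy
$$\|\mathcal F+P\|_\infty\ge1/C,\qquad\|P\|_\infty\le C\|\mathcal F+P\|_\infty.$$
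It follows that the functions $(\mathcal F+P)/\|\mathcal F+P\|_\infty$ are equicontinuous. So there are $c_1,\rho_1>0$ such that
\begin{equation}\label{e:ball}
\text{each $\mathcal F+P$ has norm at least $c_1$ on some ball of radius $2\rho_1$ in $\mathbf B$.}
\end{equation}

\textbf{Step 3: many scales.} Let $\delta_T$ be the automorphism of $\mathbf N$ given by $\Ad(a_{-T})$ in each coordinate. Fix a large $T_0\ge T_*$. Let $\bn_{n+1},\dots,\bn_{2n}$ be independent and uniformly distributed in $\mathbf B$, and put
$$\bn=\delta_{2nT_0}(\bn_{2n})\cdots\delta_{(n+1)T_0}(\bn_{n+1}).$$
Our random variables $h_*,u_i^0,u_i^1$ are the components of $\bn$. They are independent, the $\fv$-components have the same law, and all have size at most $Ce^{-\lambda_0nT_0}$. Also $\Box\alpha(h_*x)=\sum_\omega(-1)^{|\omega|}\alpha(q_\omega(\bn)x)$.

Fix $n<j\le2n$ and let $T=jT_0$. Write $\bn=\delta_T(\bn''\bn_j)\,\bn'$, where $\bn'$ is the product of the factors with index less than $j$. Then $\bn''$ has size at most $Ce^{-\lambda_0T_0}$. We choose $T_0$ so large that multiplication by $\bn''$ moves the points of $\mathbf B$ by less than $\rho_1$. With $y_\omega=a_Tq_\omega(\bn')x$, \eqref{e:rescale} gives
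$$\Box\alpha(h_*x)\Ad(a_{-T})=(\mathcal F_{T,\by}+P)(\bn''\bn_j),$$
where $\by$ and the polynomial $P$ are determined by $\bn'$ and $x$.

Let $E_j$ be the event that $\bn_j$ is within $\rho_1$ of the center of the ball provided by \eqref{e:ball}. It depends only on the factors with index at most $j$. Given those with index less than $j$, it has probability at least some fixed $c_2>0$. On $E_j$ we have $|\Box\alpha(h_*x)|\ge c_3e^{-2\Lambda nT_0}$, for a fixed $c_3>0$. Hence this inequality fails with probability at most $(1-c_2)^n$.

For small $\eps$ take the largest $n$ with $c_3e^{-2\Lambda nT_0}>\eps$. For the other $\eps$ the statement is trivial.
\end{proof}

\subsection{Cancellation}
From now on $G$ acts on $\tM$ by $g(x,r)=(gx,r)$. We take the Fourier transform in $r$. At frequency $b$, composition with $\tilde h$ becomes the unitary operator
$$T_hf(x)=e^{ib\Delta(x,h)}f(hx)$$
on $L^2(M,m)$, and $J_R$ becomes $J_Rf(x)=\int f(e^{Y/R}x)\zeta(Y)\,dY$. Let $\|\cdot\|_{\pm,b}$ be obtained from $\|\cdot\|_\pm$ by replacing $\partial_r$ with $ib$. For $h\in H^\pm$ with $|h|\le1$,
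\begin{equation}\label{e:inv}
\|T_hf-f\|\le C|h|\,\|f\|_{\pm,b}.
\end{equation}

\begin{proposition}\label{p:cancel}
If $|b|\ge1$ and $|b|^{1/\eta}\le R\le2|b|^{1/\eta}$, then
$$|\langle J_Rf_+,f_-\rangle|\le C|b|^{-\delta}\|f_+\|_{+,b}\|f_-\|_{-,b}.$$
\end{proposition}

\begin{proof}
We may assume that $\|f_\pm\|_{\pm,b}\le1$ and that $|b|$ is large. The sign of $b$ plays no role, so let $b>0$. Put
$$\kappa=\theta/8,\qquad\sigma=b^{-1+\kappa},\qquad\rho=b^{-\kappa\lambda_0/(4\Lambda)}.$$
Then $b\sigma^{1+\theta}$ and $b\sigma^{3/2}$ are at most $b^{-\kappa}$. Fix an integer $d>\Lambda/\lambda_0$, independent of $b$, with $\rho^d\le b^{-1-1/\eta}$. Let $h_*,u_i^0,u_i^1$ be given by Proposition \ref{p:nc} with $\eps=b^{-\kappa/2}$; they have size $O(\rho)$. Let $s,s'$ be independent of these and of each other, and uniformly distributed in a cube of side $\sigma$ centered at the origin of $\fs$.

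Write $f=J_Rf_+$. For $h\in H^+$ with $|h|\le1$, the substitution $Y\mapsto\Ad(h)Y$ and Lemma \ref{l:reg}(1) give $\|T_hJ_R-J_RT_h\|\le C|h|(1+bR^{-\theta})\le C|h|$. Together with \eqref{e:inv} and \eqref{e:av}, this shows that
\begin{equation}\label{e:f}
\|T_hf-f\|\le C|h|,\qquad\|f(g\,\cdot)-f\|\le CR|g|\quad(g\in G).
\end{equation}

\textbf{Step 1: a quadrilateral.} Let $u\in\fv$ and $s\in\fs$ be small. By the implicit function theorem there are unique $k\in H^-$, $h\in H^+$ and $c\in L$ near the identity, smooth in $(u,s)$, such that
$$k\,e^u=h\,e^s\,c.$$
The other simple factors commute with $G^1$, so $c\in G^1$. At $s=0$ the solution is $k=c=e$, $h=e^u$. By \eqref{e:top}, $\Ad(e^{-u})$ acts trivially on $\fg/(\fc+\fu)$. Differentiating at $s=0$, we therefore find
$$k=\exp(s+O(|s|^2)),\qquad|c|\le C|s|,\qquad|he^{-u}|\le C|s|.$$

Now let $|u|\le C\rho$ and $|s|\le C\sigma$. By invariance of $m$,
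$$\langle f,f_-\rangle=\int f(he^scx)\,\overline{f_-(ke^ux)}\,dm(x).$$
Here $f(hy)=e^{-ib\Delta(y,h)}T_hf(y)$ and $f_-(ky)=e^{-ib\Delta(y,k)}T_kf_-(y)$. By \eqref{e:f} and \eqref{e:inv} we may replace $T_hf$ by $f$ and $T_kf_-$ by $f_-$, with an error $O(\rho+\sigma)$. By Lemma \ref{l:reg}(2), $\Delta(e^ux,k)=\alpha(e^ux)s+O(\sigma^2)$. Put $f_s(x)=f(e^sx)$ and $g_u(x)=f_-(e^ux)$, and define the unitary operators
$$\Xi_{u,s}\phi(x)=e^{ib\Theta_{u,s}(x)}\phi(cx),\qquad\Theta_{u,s}(x)=\alpha(e^ux)s-\Delta(e^scx,h).$$
We have shown that
\begin{equation}\label{e:quad}
\langle f,f_-\rangle=\langle\Xi_{u,s}f_s,g_u\rangle+O(b^{-\delta}).
\end{equation}

\textbf{Step 2: the Cauchy--Schwarz inequality.} Take $u=u_1^0+\dots+u_d^0$ and let $I=\EE\langle\Xi_{u,s}f_s,g_u\rangle$. By \eqref{e:quad} it suffices to bound $I$. All the vectors $f_s$ and $g_u$ have norm at most $1$, so
$$|I|^2\le\EE_u\|\EE_s\Xi_{u,s}f_s\|^2=\EE\langle W_0f_s,f_{s'}\rangle,\qquad W_0=\Xi_{u,s'}^{-1}\Xi_{u,s}.$$
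For $1\le i\le d$ let $W_{i-1}'$ be $W_{i-1}$ with $u_i^0$ replaced by $u_i^1$, and put $W_i=(W'_{i-1})^{-1}W_{i-1}$. If $\phi$ has norm at most $1$ and does not depend on $u_i^0$, then
$$|\EE\langle W_{i-1}f_s,\phi\rangle|^2\le\EE\,\|\EE_{u_i^0}W_{i-1}f_s\|^2=\EE\langle W_if_s,f_s\rangle.$$
Applying this $d$ times gives
\begin{equation}\label{e:cs}
|I|^{2^{d+1}}\le\EE\langle W_df_s,f_s\rangle.
\end{equation}
The operator $W_d$ is a word of length $2^{d+1}$. For each $\omega$ it contains the letter $\Xi_{u_\omega,s}$ with exponent $(-1)^{|\omega|}$, and the letter $\Xi_{u_\omega,s'}$ with the opposite exponent. If $u_i^0=u_i^1$ for some $i$, the word cancels formally to the empty word.

\textbf{Step 3: evaluating the word.} We have $W_d\phi(x)=e^{ib\Theta_*(x)}\phi(z_*x)$. Here $(z_*x,\Theta_*(x))$ is the image of $(x,0)$ under the reversed word in the maps
$$(y,r)\mapsto(cy,\ r+\Theta_{u,s}(y)).$$
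In this computation the functions $\Theta_{u,s}$ are evaluated only at points $zx$ with $z\in L\cap G^1$ and $|z|\le C\sigma$. We claim that at such points
\begin{equation}\label{e:phase}
\Theta_{u,s}(zx)=\alpha(e^ux)s-\Delta(cz\,e^sx,h)+O(b^{-1-\kappa}).
\end{equation}

Indeed, $\alpha(e^uzx)s=\alpha(e^ux)s+O(\sigma^{1+\theta})$. Next, $e^scz=g\,cze^s$, where the commutator $g$ lies in $G^1$ and $|g|\le C\sigma^2$. So we must compare $\Delta(gy,h)$ with $\Delta(y,h)$. Write
$$\Delta(y,h)=\Delta(y,e^u)+\Delta(e^uy,he^{-u}).$$
By Lemma \ref{l:reg}(1), the second term changes by $O(\sigma^{1+2\theta})$ when $y$ is replaced by $gy$. For the first term we use that $\fv$ is a top space. For every $\lambda'<\lambda<\lambda''$, the integrand defining $\alpha^+|_\fv$ is $O(e^{-\lambda'|t|})$, and its Lipschitz constant along $G^1$-orbits is $O(e^{(\lambda''-\lambda')|t|})$. Hence $\alpha^+|_\fv$ is $\frac34$-H\"older along $G^1$-orbits. By \eqref{e:delta} the first term changes by $O(\sigma^{3/2})$. This proves \eqref{e:phase}.

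It follows that
$$\Theta_*(x)=\Box\alpha(x)(s-s')+r_*+O(b^{-1-\kappa}),$$
where $(z_*,r_*)$ is the image of $(e,0)$ under the same reversed word in the maps
$$(z,r)\mapsto\big(cz,\ r-\Delta(cz\,e^sx,h)\big)$$
of $L\times\RR$. In these maps $x$ is a fixed parameter. By Lemma \ref{l:reg}(2), $(z_*,r_*)$ is a smooth function of the variables $u_i^0,u_i^1$, with derivatives bounded uniformly in $x,s,s'$. It equals $(e,0)$ whenever $u_i^0=u_i^1$ for some $i$. Therefore
$$|z_*|+|r_*|\le C\prod_{i=1}^d|u_i^0-u_i^1|\le C\rho^d\le Cb^{-1-1/\eta}.$$
Thus $br_*=O(b^{-1})$, and $\|f_s(z_*\,\cdot)-f_s\|=O(b^{-1})$ by \eqref{e:f}. We may also replace $\Box\alpha(x)$ by $\Box\alpha(e^sx)$, which changes $b\Theta_*$ by $O(b\sigma^{1+\theta})$. After the substitution $e^sx\mapsto x$ we obtain
$$\langle W_df_s,f_s\rangle=\int e^{ib\,\Box\alpha(x)(s-s')}|f(x)|^2\,dm(x)+O(b^{-\kappa}).$$

\textbf{Step 4: averaging.} For $\xi\in\fs^*$ we have $0\le\EE\,e^{ib\xi(s-s')}\le\min\{1,C/(b\sigma|\xi|)\}$, and $b\sigma=b^\kappa$. Put
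$$\vartheta(x)=\EE\min\Big\{1,\ \frac{C}{b^\kappa|\Box\alpha(x)|}\Big\},$$
the expectation being over the $u_i^0,u_i^1$. By \eqref{e:cs} and Step 3,
$$|I|^{2^{d+1}}\le\int\vartheta\,|f|^2\,dm+Cb^{-\kappa}.$$
Since $|f(h_*x)|=|T_{h_*}f(x)|$, \eqref{e:f} gives
$$\int\vartheta\,|f|^2\,dm=\EE\int\vartheta(h_*x)|f(h_*x)|^2\,dm\le\sup_x\EE\,\vartheta(h_*x)+C\rho.$$
By Proposition \ref{p:nc}, $\EE\,\vartheta(h_*x)\le Cb^{-\kappa/2}+Cb^{-\delta}$ for every $x$. Hence $|I|\le Cb^{-\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
If $\alpha^+$ and $\alpha^-$ are both smooth, Proposition \ref{p:smooth} applies. Replacing $X$ by $-X$ reverses the flow and exchanges $\alpha^+$ and $\alpha^-$ up to sign. So we may assume that $\alpha^-$ is not smooth. We define $P_R$ with the action $g(x,r)=(gx,r)$ and check condition (2) of Proposition \ref{p:crit}. Let $\|F_\pm\|_\pm\le1$.

Since $U_i=\tilde U_i-(\alpha^+U_i)\partial_r$, we have $\|U_iQ_RF_+\|\le CR^\eta$. Likewise $\|S_iQ_RF_-\|\le CR^\eta$. By Lemma \ref{l:unc}, the first term of \eqref{e:two} contributes at most $CR^{2\eta-1/5}\le CR^{-1/10}$.

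The second term involves only the frequencies $R^\eta<|b|\le(2R)^\eta$. We apply Proposition \ref{p:cancel}, with $2R$ in place of $R$, at each of them. By the Cauchy--Schwarz inequality in $b$ and Plancherel's theorem, this term contributes at most $CR^{-\eta\delta}$. So $\varphi$ is exponentially mixing.
\end{proof}

\section{Applications}

\subsection{Proof of Theorem B}
Write $\varphi_t(x)=a_Tx$ with $\tau_T(x)=t$, so that $T$ is comparable to $t$. For $Z\in\fg$,
$$D_x\varphi_t(Z)=\Ad(a_T)Z-\frac{X}{\tau(a_Tx)}\int_0^Td\tau(a_\xi x)\Ad(a_\xi)Z\,d\xi.$$
Hence $D\varphi_t$ preserves $\fc$, $\fc+\fs$ and $\fc+\fu$. It grows at most polynomially on $\fc+\fs$ as $t\to+\infty$, and on $\fc+\fu$ as $t\to-\infty$. The leaves $\{p\tilde h(x,0):h\in H^\pm\}$ are smooth, uniformly in $x$, and by \eqref{e:rel} they are exponentially expanded and contracted respectively. So $f$ is partially hyperbolic with center bundle $\fc$, dynamically coherent, and has subexponential growth in the center.

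We deduce property (EM) by thickening. Let $W=W^u_f(x,\rho)$ with $\rho$ at most a small $\rho_0$, and let $\phi,\psi$ have $C^1$ norm at most $1$. For $q$ near the identity in $H^-L$ and $y\in W$, the map $(q,y)\mapsto qy$ is a smooth embedding onto an open subset of $M$, with uniform bounds. Let $j(q,y)$ be the density of $\mu$ with respect to $dq\,dm^u_x(y)$. Choose a probability density $\zeta_\eps(q)$ supported in $\{|q|\le\eps\}$, with Lipschitz constant at most a power of $1/\eps$. Let $\chi_\eps(y)=\min\{1,\operatorname{dist}(y,\partial W)/\eps\}$, and define
$$\Psi(qy)=\zeta_\eps(q)\,\chi_\eps(y)\,\psi(y)/j(q,y).$$
Extended by zero, $\Psi$ has Lipschitz norm at most $C\eps^{-K}$ for a fixed $K$. By the polynomial growth along $\fc+\fs$,
$$\int\Psi\,d\mu=\int_W\psi\,dm_x^u+O(\eps),$$
$$\int(\phi\circ f^n)\Psi\,d\mu=\int_W(\phi\circ f^n)\psi\,dm^u_x+O(\eps n^C).$$
By Theorem A the error in property (EM) is at most $C(\eps n^C+\eps^{-K}e^{-\gamma n})$. Taking $\eps$ to be a small constant times $e^{-\gamma n/(2K)}$ proves property (EM).

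Theorem C of \cite{Wu} states that if a dynamically coherent partially hyperbolic diffeomorphism has subexponential growth in the center and property (EM), then in the $C^1$ topology $\htop$ is lower semicontinuous and $\htop^u$ is continuous at it. It remains to prove that $\htop$ is upper semicontinuous at $f$. By \cite{HSX,HHW} (see \cite[Section 2]{Wu}), the entropy of an ergodic measure of a partially hyperbolic $g$ is at most $\htop^u(g)$ plus the sum of its positive center exponents. So for $g$ near $f$ and every $n\ge1$,
$$\htop(g)\le\htop^u(g)+\frac{\dim\fc}{n}\log^+\max_x\|D_xg^n|_{E^c_g}\|.$$
Let $g\to f$ and then $n\to\infty$. We get $\limsup_{g\to f}\htop(g)\le\htop^u(f)\le\htop(f)$. \qed

\subsection{Examples}
\subsubsection{Geodesic flows}
Consider a closed locally symmetric manifold of negative curvature. Its geodesic flow is a smooth factor of a homogeneous flow on $G/\Gamma$ with $G$ simple of real rank one. Time changes lift to $G/\Gamma$, and exponential mixing passes to factors. So every smooth time change of the geodesic flow is exponentially mixing. For these Anosov flows, the continuity of entropy at time-one maps is due to Saghin and Yang \cite{SY}.

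\subsubsection{Frame flows and Weyl chamber flows}
The frame flow of a closed oriented hyperbolic $n$-manifold is a homogeneous flow on $SO_0(n,1)/\Gamma$. Theorem A applies to all its smooth time changes, including those whose speed depends on the whole frame. It also applies to every nontrivial one-parameter diagonal subgroup acting on a compact quotient of $SL(n,\RR)$, whether regular or singular, and to its product with a commuting unipotent flow.

By \cite{DKR}, an exponentially mixing $C^2$ diffeomorphism preserving a smooth measure is Bernoulli. So all these time changes are Bernoulli flows.

\subsection{Toral automorphisms}\label{s:toral}

\begin{proof}[Proof of Theorem C]
Suppose first that $\tau=\bar\tau+Xw$ with $\bar\tau$ constant. If $\varpi:M\to\RR/\ZZ$ is the projection to the base circle, then $\varpi+w/\bar\tau$ has constant nonzero derivative along $\varphi$. So $\varphi$ is not topologically mixing.

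To prove the alternative, we may pass to the double cover given by the square of the automorphism. Indeed exponential mixing passes to factors, and a solution $w$ on the cover can be averaged over the deck group. The square has a real logarithm. So we may assume that $M=G/\Gamma$, with $G=\RR^n\rtimes\RR$ and $\Gamma=\ZZ^n\rtimes\ZZ$. Then $\fc=\RR X$ and $\fu\oplus\fs=\RR^n$. Section 2 applies without change, except that \eqref{e:span} fails. The proof of Proposition \ref{p:crit} only used that $a_t$ and $H^\pm$ generate $G$.

Suppose that $\alpha^+$ and $\alpha^-$ are smooth. Together they define a $1$-form $\alpha$ along the torus fibers, whose coefficients have zero mean on each fiber. For $Y,Y'\in\RR^n$ we have $[\tilde Y,\tilde Y']=w_{Y,Y'}\partial_r$, where $w_{Y,Y'}=Y(\alpha Y')-Y'(\alpha Y)$. By \eqref{e:rel} these functions span a finite dimensional flow invariant space. By Lemma \ref{l:eig} they are constant on fibers, and since they have zero mean they vanish. Thus $\alpha$ is the fiberwise differential of a smooth function $w$, and $\Delta(x,h)=w(hx)-w(x)$. Now \eqref{e:rel} shows that $w\circ a_t-w+\tau_t$ is constant on fibers. So $\tau+Xw$ is a function on the base circle, and such a function is a constant plus an $X$-derivative. This is the second case of the theorem.

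Otherwise we may assume that $\alpha^-$ is not smooth. We repeat Section 4 with $\fv=\fu$, which satisfies \eqref{e:top}. The following are the only changes.
\begin{itemize}
\item Lemma \ref{l:top} holds because $\fv+\fc+\fs=\fg$.
\item Lemma \ref{l:min} holds because $H^+$ has dense orbits in each torus fiber.
\item In Proposition \ref{p:cancel} we have $k=e^s$, $h=e^u$ and $c=e$. Hence $z=e$ throughout Step 3, and \eqref{e:phase} holds trivially.
\item In Lemma \ref{l:unc} we add $\|Xf_+\|$ to the first bracket. The basis of $\fg$ now consists of the $U_i$, the $S_i$ and $X$, and $X$ is treated like the $U_i$. In the final estimate, $X=\tilde X+\tau\partial_r$ gives $\|XQ_RF_+\|\le CR^\eta$.
\end{itemize}
So Proposition \ref{p:crit} applies and $\varphi$ is exponentially mixing.
\end{proof}

\subsection{Concluding remarks}\label{s:concl}
Theorem B settles the question of \cite{Wu} on time changes for all simple groups, and for all semisimple groups when the flow is partially hyperbolic in every factor. Two problems are not solved here.
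\begin{enumerate}
\item Let $\Gamma$ be an irreducible lattice in a product, and let $X$ be quasiunipotent in one of the factors. Then \eqref{e:span} fails, and local averages along the strong leaves give no smoothing in the direction of that factor. We do not know whether all smooth time changes are exponentially mixing in this case.
\item Wu also asks about property (EM) for general perturbations of the translation $a_1$. Our proof uses that a time change keeps the weak stable and weak unstable foliations smooth, which a general perturbation does not.
\end{enumerate}

\end{document}
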